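\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Cyl}{\mathbf{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}

\title{The Area of the Vortex Set of Ginzburg--Landau Minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Jacobians and the normalized energies of minimizers of the complex Ginzburg--Landau functional are known to converge to a solution of Plateau's problem in codimension two. These quantities do not control the size of the vortex set $\{u_\eps=0\}$ itself. We prove that, in every dimension $n\geq3$, the $(n-2)$-dimensional Hausdorff measure on the vortex set converges in the interior to the mass measure of the limiting current, multiplicity included. Outside a set of vanishing measure, each zero is modelled on the straight vortex of degree one. No regularity of the limiting current is assumed. For stable solutions with logarithmic energy, we show that the measure of the vortex set is locally bounded independently of $\eps$.
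\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

In \cite{LR}, Lin and Rivi\`ere study minimizers $u:\Omega\subset\R^n\to\C$ of the Ginzburg--Landau energy
\[
E_\eps(u;\Omega)=\int_\Omega e_\eps(u),\qquad e_\eps(u)=\frac{|\nabla u|^2}{2}+W_\eps(u),\qquad W_\eps(u)=\frac{(1-|u|^2)^2}{4\eps^2},
\]
extending the planar theory of Bethuel, Brezis and H\'elein \cite{BBH}. They show that, as $\eps\to0$, the energy concentrates on an area-minimizing current $T$ of dimension $n-2$. The work of Jerrard and Soner \cite{JS} and of Alberti, Baldo and Orlandi \cite{ABO} identifies $\pi T$ with the limit of the Jacobians $Ju=du^1\wedge du^2$. For general critical points, Bethuel, Brezis and Orlandi \cite{BBO} obtain a stationary varifold, and Pigati and Stern \cite{PS} show that its density need not be an integer. Minimizers for more general potentials are treated by Canevari, Fu and Wang \cite{CFW}.

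The geometric object behind this theory is the {\bf vortex set}
\[
Z(u):=\{z\in\Omega:u(z)=0\}.
\]
It converges in the Hausdorff distance to the concentration set \cite{PS}. However, the results above leave open whether its area converges to the area of $T$, and even whether this area stays bounded. The zero set could be crumpled on scales $\eps^{1-o(1)}$, or be accompanied on such scales by pairs of sheets of opposite degree. Either would change the area by a definite amount, while costing only $o(|\log\eps|)$ in energy and leaving the limit of the Jacobians unchanged.

One way to exclude this behavior is to classify entire minimizers. Sandier and Shafrir \cite{SS} do so in $\R^3$ under an energy restriction, and the recent preprint \cite{GM} studies rigidity in dimensions three and four. For the self-dual abelian Higgs model, De Philippis, Halavati and Pigati \cite{DHP} prove rigidity of minimizers of density one. In this paper we determine the limiting area in all dimensions, allowing $T$ to have singularities and higher multiplicity. The only classification we use is the planar one.

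Our main results are the following. Throughout, $n\geq3$, $\|T\|$ is the mass measure of $T$, and measures on an open set converge against continuous functions of compact support.

\begin{theorem}\label{ThmDirichlet}
Let $\Omega\subset\R^n$ be a smooth bounded domain, let $g\in H^{1/2}(\partial\Omega;S^1)$, and let $u_j$ minimize $E_{\eps_j}$ among maps with trace $g$, where $\eps_j\to0$. Along a subsequence, $\pi^{-1}Ju_j$ converges to a mass-minimizing integral current $T$, and
\[
\Ha^{n-2}\llcorner Z(u_j)\wto\|T\|\qquad\text{in }\Omega.
\]
In fact, the sets $Z(u_j)$, taken with multiplicity one, converge in $\Omega$ as varifolds to the varifold of $T$.
\end{theorem}

Thus, where $T$ has multiplicity $m$, the vortex set has $m$ times the area of its Hausdorff limit. The theorem comes from a local statement. The terms used in it are defined in Section \ref{Prelim}; a point is $\delta$-regular if, at scale $\eps$, the map is $\delta$-close there to a straight vortex of degree one.

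\begin{theorem}\label{ThmLocal}
Let $u_j$ be local minimizers of $E_{\eps_j}$ in an open set $\Omega\subset\R^n$, with $|u_j|\leq1$ and $\eps_j\to0$. Suppose that
\[
\frac{e_{\eps_j}(u_j)}{\pi|\log\eps_j|}\,dz\wto\mu\qquad\text{and}\qquad\frac1\pi Ju_j\to T
\]
for a Radon measure $\mu$ and a current $T$. Then:
\begin{enumerate}
\item For each compact $K\subset\Omega$ we have $\limsup_j\Ha^{n-2}(Z(u_j)\cap K)<\infty$, and every subsequential limit $\zeta$ of $\Ha^{n-2}\llcorner Z(u_j)$ satisfies
\[
\|T\|\leq\zeta\leq\mu.
\]
\item If $\zeta=\|T\|$, then along that subsequence $Z(u_j)$ converges as a varifold to the varifold of $T$.
\item For each $\delta>0$ and each compact $K\subset\Omega$, the $\Ha^{n-2}$-measure of the set of points of $Z(u_j)\cap K$ which are not $\delta$-regular tends to zero.
\end{enumerate}
\end{theorem}

For the uniform bound alone, stability is enough.

\begin{theorem}\label{ThmStable}
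Let $K$ be a compact subset of an open set $\Omega\subset\R^n$, and let $\Lambda>0$. There are $\eps_0,C>0$, depending only on $n,\Lambda,K,\Omega$, such that every stable solution $u$ in $\Omega$ with $|u|\leq1$, $\eps<\eps_0$ and $E_\eps(u;\Omega)\leq\Lambda|\log\eps|$ satisfies
\[
\Ha^{n-2}(Z(u)\cap K)\leq C.
\]
\end{theorem}

These are interior statements, and we do not claim that the whole vortex set is smooth.

\section{Preliminaries}\label{Prelim}

Subsection \ref{subsec:back} fixes notation, lists the results we quote, and deduces Theorem \ref{ThmDirichlet} from Theorem \ref{ThmLocal}. Subsection \ref{subsec:key} states the two estimates on which the paper rests. Subsection \ref{subsec:outline} describes their proofs.

\subsection{Solutions, Minimizers and Vortices}\label{subsec:back}

We put $k=n-2$ and $\lambda=|\log\eps|$. The unit ball of $\R^k$ has volume $\omega_k$, and $B_r(A)$ is the open $r$-neighborhood of a set $A$. We identify $\C$ with $\R^2$, with inner product $\la\cdot,\cdot\ra$, and we identify $2$-forms with $k$-currents by the Hodge star. We usually write $E,e,W$ without $\eps$ and $u$. For a sequence of maps $u_j$, each associated quantity carries the index $j$.

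\begin{definition}
A {\bf solution} is a smooth map $u:\Omega\to\C$ with $|u|\leq1$ and
\[
-\Delta u=\eps^{-2}(1-|u|^2)u.
\]
It is {\bf stable} if, for all compactly supported $\varphi\in H^1(\Omega;\C)$,
\[
\Q(\varphi):=\int|\nabla\varphi|^2-\eps^{-2}(1-|u|^2)|\varphi|^2+2\eps^{-2}\la u,\varphi\ra^2\geq0.
\]
It is a {\bf local minimizer} if no compactly supported $H^1$ perturbation lowers its energy. Local minimizers are stable. The {\bf core} and the {\bf normalized energy} of a solution are
\[
S=\{|u|\leq\tfrac12\}\qquad\text{and}\qquad\mu_u=\frac{e}{\pi\lambda}\,dz.
\]
We abbreviate $\mu_{u_j}$ to $\mu_j$.
\end{definition}

The map $u(p+r\,\cdot)$ is a solution with parameter $\eps/r$. By elliptic regularity, solutions with $\eps=1$ are bounded in every $C^m$ norm in the interior. By the analytic estimates of \cite{Mo}, the real components $u^1,u^2$ of such a solution in $B_2$ extend holomorphically, with a uniform bound, to a fixed complex neighborhood of $\overline{B}_1$. For general $\eps$ we have $|\nabla u|\leq C/\eps$ at distance $\eps$ or more from $\partial\Omega$.

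The following clearing-out theorem is due to Bethuel, Brezis and Orlandi \cite{BBO}; for this formulation see \cite[Section 1.2]{PS}.

\begin{theorem}\label{clearing}
For each $\beta\in(0,1)$ there is $\eta=\eta(n,\beta)>0$ such that, if $u$ is a solution in $B_r(z)$, $\eps\leq\eta r$ and $E(B_r(z))\leq\eta r^k\log(r/\eps)$, then $|u(z)|>\beta$.
\end{theorem}

Let $V(x)=f(|x|)x/|x|$ be the radial solution of degree one on $\R^2$, with $\eps=1$. Here $f(0)=0$, $f'>0$ on $[0,\infty)$ and $f(\infty)=1$ \cite{HH}, so $V$ is a diffeomorphism of $\R^2$ onto the open unit disc. By \cite{BMR},
\begin{equation}\label{BMR}
\int_{\R^2}2W_1(V)=\pi.
\end{equation}

\begin{theorem}[Mironescu \cite{Mi}, Sandier \cite{Sa}, Shafrir \cite{Sh}]\label{planar}
Every nonconstant local minimizer on $\R^2$ with $\eps=1$ is the composition of $V$ with an isometry of $\R^2$.
\end{theorem}

\begin{definition}
A {\bf straight vortex} is a map $z\mapsto V(Az+b)$, where $b\in\R^2$ and $A:\R^n\to\R^2$ is linear with $AA^{T}=I$. Its zero set is its {\bf axis}. A point $z$ is {\bf $\delta$-regular} for $u$ if $u(z+\eps\,\cdot)$ is within $\delta$ of a straight vortex in $C^1(B_{1/\delta})$.
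\end{definition}

By \cite{JS,ABO}, the current $T$ in Theorem \ref{ThmLocal} is integer rectifiable. For the Dirichlet problem we also have the following.

\begin{theorem}[{\cite[Corollaries 1.2 and 5.6]{ABO}}]\label{thm:ABO}
In the setting of Theorem \ref{ThmDirichlet}, there are a subsequence and a mass-minimizing integral $k$-current $T$ such that $\pi^{-1}Ju_j\to T$ and $\mu_j\wto\|T\|$ in $\Omega$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{ThmDirichlet}]
Truncation shows that $|u_j|\leq1$. By Theorem \ref{thm:ABO}, we may apply Theorem \ref{ThmLocal} with $\mu=\|T\|$. Every subsequential limit $\zeta$ then equals $\|T\|$.
\end{proof}

\subsection{Key Theorems}\label{subsec:key}

The first estimate concerns the scale $\eps$ and needs no energy bound.

\begin{theorem}\label{unitbound}
There are $R_0,C>0$, depending only on $n$, such that every stable solution $u$ in $B_{R_0\eps}(z)$ satisfies $\Ha^k(Z(u)\cap B_\eps(z))\leq C\eps^k$.
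\end{theorem}

Stability cannot be omitted here, as the solution $\tanh(z_1/(\sqrt2\eps))$ shows.

The second estimate concerns a measure which records both the potential energy near the core and the failure of $u$ to be two-dimensional there.

\begin{definition}\label{def:core}
The {\bf tilt} of $u$ at $z$ is
\[
\tau(z):=\min_\Pi\ \eps^{-k}\int_{B_\eps(z)}|\nabla_\Pi u|^2,
\]
where $\Pi$ ranges over $k$-planes and $\nabla_\Pi$ is the gradient along $\Pi$. Given $R,L\geq1$, the {\bf core measure} of $u$ is
\[
\sigma:=\big(2W\,{\bf1}_{B_{R\eps}(S)}+L\eps^{-2}\tau\,{\bf1}_S\big)\,dz.
\]
We use it only at distance more than $2R\eps$ from the boundary of the domain.
\end{definition}

The core measure scales like $\Ha^k$. Since $\tau\leq C$, and $W\geq c\eps^{-2}$ on $S$, we have
\begin{equation}\label{sigmaW}
\sigma\leq C(n,L)\,W\,dz.
\end{equation}
By Fubini's theorem, for each Borel set $A$ and each $k$-plane $\Pi$,
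\begin{equation}\label{sigmatilt}
\sigma(A)\leq\int_A2W+C(n)L\int_{B_\eps(A)}|\nabla_\Pi u|^2.
\end{equation}

\begin{assumption}\label{standing}
The maps $u_j$ are local minimizers in $\Omega$, $\eps_j\to0$, and $\mu_j\wto\mu$ for a Radon measure $\mu$ on $\Omega$.
\end{assumption}

\begin{theorem}\label{corebound}
Under Assumption \ref{standing}, for all $R,L\geq1$ and all compact $K\subset\Omega$,
\[
\limsup_{j\to\infty}\sigma_j(K)\leq\pi\mu(K).
\]
\end{theorem}

The right side does not depend on $L$. This forces the tilt to vanish on average.

\subsection{Outline of the Argument}\label{subsec:outline}

Section \ref{Identities} collects the consequences of stationarity. In Section \ref{Stable} we prove Theorems \ref{unitbound} and \ref{ThmStable}. If a stable entire solution vanished on a hypersurface, its phase could be rotated on one side only, and we show that this leads to an instability. We then count zeros on complex two-dimensional slices, as Han, Hardt and Lin \cite{HHL} do for singular sets of elliptic equations.

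Sections \ref{Flatness} to \ref{Core} prove Theorem \ref{corebound}. The monotone energy ratio is $O(\lambda)$, and there are about $\lambda$ dyadic scales between $\eps$ and $1$. At a typical scale its increment is therefore $O(1)$. Section \ref{Flatness} turns this pinching into flatness, by subtracting radial derivatives based at different centers. This is the mechanism of the $L^2$ best-approximation estimate of Naber and Valtorta \cite{NV}, which appears for the frequency function in \cite{DMSV} and \cite{De}. Here it places the energy near the graph of $\lambda^{-1/2}h$, with $h$ bounded in $W^{1,2}$.

Section \ref{Comparison} works near a point of differentiability of $h$. We shrink the two-dimensional slices of $u$ to a point vortex, and then expand this point vortex into the slice of least energy. The operation costs $o(1)$ and removes all dependence on the remaining variables. Section \ref{Core} selects a ball and a scale at which to apply these results, and Section \ref{Area} deduces Theorem \ref{ThmLocal}.

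\section{Consequences of Stationarity}\label{Identities}

The stress-energy tensor $\mathbf{T}_{ab}=e\,\delta_{ab}-\la\partial_au,\partial_bu\ra$ of a solution is divergence free. So is the vector field $\la iu,\nabla u\ra$.

\begin{definition}
The {\bf energy ratio} and the {\bf pinching} of $u$ on $B_r(p)$ are
\begin{align*}
\theta(p,r)&:=r^{-k}E(B_r(p)),\\
G(p,r)&:=r^{-k-2}\int_{B_r(p)}|(z-p)\cdot\nabla u|^2\,dz+r^{-k}\int_{B_r(p)}2W.
\end{align*}
\end{definition}

We write $z=(x,y)\in\R^2\times\R^k$ and $P=\{x=0\}$, and we let $(\varrho,\vartheta)$ be polar coordinates for $x$. Balls in the two factors are denoted by $D_r$ and $B'_r(y)$. We put $\Cyl_r(y)=D_r\times B'_r(y)$ and $\Cyl_r=\Cyl_r(0)$.

\begin{lemma}\label{identities}
For any solution, $\theta(p,r)$ is nondecreasing in $r$, and
\begin{equation}\label{pinchsum}
\int_0^{r}G(p,t)\,\frac{dt}{t}\leq\theta(p,r).
\end{equation}
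Moreover, for each compactly supported Lipschitz function $\chi=\chi(\varrho,y)$,
\begin{equation}\label{pohozaev}
\int\chi\big(|\nabla_yu|^2+2W\big)=\int-\varrho\,\partial_\varrho\chi\,\big(e-|\partial_\varrho u|^2\big)+\la x\cdot\nabla_xu,\nabla_y\chi\cdot\nabla_yu\ra.
\end{equation}
\end{lemma}

The next bound is well known (cf. \cite{BBO,PS}). We include the short proof.

\begin{lemma}\label{potential}
Let $u$ be a solution in $\Omega$ with $E(\Omega)\leq\Lambda\lambda$, and let $K\subset\Omega$ be compact. If $\eps<\eps_0(n,K,\Omega)$, then
\[
\eps^{-2}|S\cap K|+\int_{K\cap B_{\sqrt\eps}(S)}W\leq C(n,\Lambda,K,\Omega).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{identities}]
The trace of $\mathbf{T}$ is $ke+2W$. Integrating $\operatorname{div}(\mathbf{T}(z-p))$ over $B_r(p)$ gives
\[
\partial_r\theta(p,r)=r^{-k}\int_{\partial B_r(p)}|\partial_\nu u|^2+r^{-k-1}\int_{B_r(p)}2W.
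\]
By Fubini's theorem, the first term of $G$ contributes at most
\[
\frac1{k+2}\int_{B_r(p)}|z-p|^{-k}|\partial_\nu u|^2
\]
to the left side of (\ref{pinchsum}). This proves (\ref{pinchsum}). Identity (\ref{pohozaev}) is $\int\mathbf{T}:\nabla X=0$ for $X=(\chi x,0)$, because $2e-|\nabla_xu|^2=|\nabla_yu|^2+2W$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{potential}]
Let $p\in S\cap B_{\sqrt\eps}(K)$. By monotonicity and (\ref{pinchsum}), there is $r_p\in[\eps^{1/2},\eps^{1/4}]$ with $G(p,5r_p)\leq C$. Theorem \ref{clearing} then gives
\[
\int_{B_{5r_p}(p)}W\leq Cr_p^k\leq\frac{C}{\lambda}E(B_{r_p}(p)).
\]
The balls $B_{r_p}(p)$ cover $K\cap B_{\sqrt\eps}(S)$. Summing over a disjoint Vitali subfamily bounds the integral. The volume bound follows from $W\geq c\eps^{-2}$ on $S$.
\end{proof}

\section{Zeros of Stable Solutions}\label{Stable}

Let $\mathcal{S}$ be the class of stable solutions on $\R^n$ with $\eps=1$. It is invariant under translations and compact in $C^\infty_{\rm loc}$. It does not contain $0$, since the form $\int|\nabla\varphi|^2-|\varphi|^2$ takes negative values. By analyticity, the zero set of each $U\in\mathcal{S}$ is Lebesgue null.

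\begin{lemma}\label{noseparation}
Let $U\in\mathcal{S}$, and let $O\subset\R^n$ be a nonempty open set with $\partial O\subset Z(U)$. Then $|\R^n\setminus O|=0$.
\end{lemma}

The case of bounded $O$ explains the idea. There $iU{\bf1}_O$ is a compactly supported null vector of the nonnegative form $\Q$. It therefore solves the linearized equation, which contradicts analyticity. For unbounded $O$, we compare the cost of a cutoff with the size of $\partial O$.

\begin{lemma}\label{coprime}
If $U\in\mathcal{S}$ and $U(p)=0$, then the holomorphic germs of $U^1$ and $U^2$ at $p$ are relatively prime.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{noseparation}]
Suppose that $|\R^n\setminus O|>0$. Put $\varphi_0=iU{\bf1}_O$ and $\varphi_1=iU-\varphi_0$. Both maps are Lipschitz, with the constant of $U$. The function
\[
m(r):=\min_{a=0,1}\int_{B_r}|\varphi_a|^2
\]
is nondecreasing, positive for large $r$, and at most $Cr^n$. We will show that it tends to zero.

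Let $\Lin\varphi=-\Delta\varphi-(1-|U|^2)\varphi+2\la U,\varphi\ra U$. We have $\Lin(iU)=0$, and so $\Lin\varphi_0=-\Lin\varphi_1$. Testing $\Lin(iU)=0$ with $\chi^2\varphi_a$ gives
\begin{equation}\label{nullvector}
\Q(\chi\varphi_a)=\int|\varphi_a|^2|\nabla\chi|^2,\qquad\chi\in C_c^\infty(\R^n).
\end{equation}
Take $\chi=1$ on $B_{3r}$, supported in $B_{6r}$, with $|\nabla\chi|\leq C/r$. Since $0\leq\Q(\psi)\leq2\|\psi\|_{H^1}^2$, the Cauchy--Schwarz inequality for $\Q$ yields
\begin{equation}\label{dualbound}
\|\Lin\varphi_0\|^2_{H^{-1}(B_{3r})}\leq Cr^{-2}m(6r).
\end{equation}
Here $H^{-1}$ is the dual of $H^1_0$ with the full $H^1$ norm.

Let $F(p)=|O\cap B_3(p)|/|B_3|$. For a number $\kappa=\kappa(n)<\frac14$ to be fixed below, put
\[
A_0=\{F\leq\kappa\},\qquad A_1=\{F\geq1-\kappa\},\qquad A_*=\R^n\setminus(A_0\cup A_1).
\]
We claim that $\|\Lin\varphi_0\|_{H^{-1}(B_3(p))}\geq c>0$ for all $p\in A_*$. If not, translate a sequence of offending points to the origin. A subsequence of the translates of $(U,\varphi_0)$ converges locally uniformly to a pair $(U_\infty,\varphi)$, where $U_\infty\in\mathcal{S}$ and $\varphi$ solves the linearized equation at $U_\infty$ in $B_3$. Thus $\varphi$ is analytic in $B_3$. Since $|\varphi|^2|iU_\infty-\varphi|^2=0$, either $\varphi\equiv0$ or $\varphi\equiv iU_\infty$ there. As $U_\infty\neq0$ almost everywhere, the values of $F$ tend to $0$ or to $1$. This contradiction proves the claim.

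The square of the $H^{-1}$ norm is superadditive over disjoint balls. Applying the claim on a maximal $6$-separated subset of $A_*\cap B_{2r}$, and using (\ref{dualbound}), we find for $r\geq3$ that
\[
|A_*\cap B_{2r}|\leq Cr^{-2}m(6r).
\]
The truncation of $F$ to $[\kappa,1-\kappa]$ has a dimensional Lipschitz constant, and its gradient vanishes almost everywhere outside $A_*$. The $L^1$ Poincar\'e inequality therefore gives $\min_a|A_a\cap B_{2r}|\leq Cr|A_*\cap B_{2r}|$. Hence there is an index $a=a(r)$ with
\begin{equation}\label{onecolor}
|B_{2r}\setminus A_a|\leq Cr^{-1}m(6r).
\end{equation}

If $p\in A_a$, then $\varphi_a$ vanishes on all but a fraction $\kappa$ of $B_3(p)$. The inequalities of H\"older and Sobolev, together with (\ref{nullvector}), give
\[
\int_{B_1(p)}|\varphi_a|^2\leq C(n)\kappa^{2/n}\int_{B_3(p)}|\varphi_a|^2.
\]
Let $t\leq2r-1$. Integrate this over $p\in B_{t+1}\cap A_a$, and use (\ref{onecolor}) and $|\varphi_a|\leq1$ for the other $p\in B_{t+1}$. For $\kappa(n)$ small we obtain
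\[
\int_{B_t}|\varphi_a|^2\leq\frac12\int_{B_{t+4}}|\varphi_a|^2+Cr^{-1}m(6r).
\]
Iterating from $t=r$ gives
\[
m(r)\leq Cr^n2^{-r/4}+Cr^{-1}m(6r).
\]
So $m(r)=O(r^b)$ implies $m(r)=O(r^{b-1})$. Starting from $b=n$, we conclude that $m(r)\to0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coprime}]
At each real point, a greatest common divisor of the germs of $U^1,U^2$ differs from its complex conjugate germ by a unit. It can therefore be chosen real on $\R^n$. Relative primality of holomorphic germs is an open condition, so a representative remains a greatest common divisor at nearby points. We obtain a cover of $\R^n$ by balls carrying real analytic functions $f_\alpha$, whose quotients are analytic and nowhere zero on overlaps.

Since $\R^n$ is simply connected, we can change signs so that all these quotients are positive. The open set $O=\bigcup_\alpha\{f_\alpha>0\}$ then has $\partial O\subset Z(U)$ and is disjoint from each $\{f_\alpha<0\}$. By Lemma \ref{noseparation}, no $f_\alpha$ takes both signs.

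Suppose that $f_\alpha(p)=0$, and choose a component $U^a\not\equiv0$. Since $\Delta U^a=-(1-|U|^2)U^a$, its lowest Taylor term $H$ at $p$ is a harmonic polynomial. It factors as $H=H_1H_2$, where $H_1$ is the lowest Taylor term of $f_\alpha$ and has positive degree. Orthogonality to polynomials of lower degree gives
\[
0=\int_{S^{n-1}}HH_2=\int_{S^{n-1}}H_1H_2^2.
\]
Thus $H_1$ takes both signs (this is the argument of Brelot and Choquet \cite{BC}), and so does $f_\alpha$. This contradiction shows that $f_\alpha(p)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unitbound}]
Take $\eps=1$ and $z=0$. If the theorem fails, there are stable solutions $u_j$ in $B_j$ with $\Ha^k(Z(u_j)\cap B_1)>j$. A subsequence converges to some $U\in\mathcal{S}$, and the holomorphic extensions $F_j$ of $(u_j^1,u_j^2)$ converge uniformly near $\overline B_1$ to the extension $F$ of $(U^1,U^2)$. By compactness, it suffices to bound the measure of $Z(u_j)$ in a fixed neighborhood of each zero $p\in\overline B_1$ of $U$.

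By Lemma \ref{coprime}, the germ of $\{F=0\}$ at $p$ has complex dimension $n-2$. So does its tangent cone. The complex $2$-planes which meet this cone nontrivially form a proper algebraic subset of the complex Grassmannian, whose real points are a null set in the real Grassmannian. We can therefore choose orthonormal coordinates centered at $p$ such that $0$ is an isolated zero of $F$ on every complex coordinate $2$-plane.

Fix one such plane, with coordinates $x\in\C^2$ and complementary coordinates $y$. Choose a small $r$ with $F(x,0)\neq0$ for $0<|x|\leq r$. For small $|y|$ and large $j$,
\[
|F_j(x,y)-F(x,0)|<|F(x,0)|\qquad\text{when }|x|=r.
\]
By Rouch\'e's theorem in two variables, $F_j(\cdot,y)$ has at most $N$ zeros in $\{|x|<r\}$, where $N$ is the multiplicity of $F(\cdot,0)$ at $0$.

Thus, in a fixed neighborhood of $p$, every coordinate projection of $Z(u_j)$ to $\R^k$ has fibers of bounded cardinality. The real analytic set $Z(u_j)$ has dimension at most $k$ there. The Jacobians of the coordinate projections on any $k$-plane sum to at least $1$, so the area formula bounds its measure independently of $j$.
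\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmStable}]
We may assume $R_0\geq2$. Let $A$ be a Borel set with $B_{R_0\eps}(A)\subset\Omega$. By the gradient bound, $B_{c\eps}(z)\subset S$ for each $z\in Z(u)\cap A$, where $c=c(n)<\frac12$. Applying Theorem \ref{unitbound} at the points of a maximal $\eps$-separated subset of $Z(u)\cap A$, we obtain
\begin{equation}\label{areavolume}
\Ha^k(Z(u)\cap A)\leq C\eps^{-2}|S\cap B_\eps(A)|.
\end{equation}
Now take $A=K$, and apply Lemma \ref{potential} to a compact neighborhood of $K$.
\end{proof}

\section{Pinching and Flatness}\label{Flatness}

From here to the end of Section \ref{Core}, the parameters $R,L$ of the core measure are fixed. The present section does not use minimality. It describes solutions whose pinching is bounded at two scales.

\begin{definition}\label{def:window}
Let $M\geq1$ and $0<s<\frac1{10}$. An {\bf $(M,s)$-window} is a sequence of solutions $u_j$ on $B_{12}\supset\Cyl_8$, with $\eps_j\to0$ and $S_j\cap\Cyl_5\neq\varnothing$, such that
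\begin{align}
\mu_j(\Cyl_8)+\int_{\Cyl_8}|\nabla_yu_j|^2+|x\cdot\nabla_xu_j|^2+W_j&\leq M,\label{win1}\\
\int_{\Cyl_3}G_j(z,s)\,d(\mu_j+\sigma_j)(z)&\leq M.\label{win2}
\end{align}
\end{definition}

In this section the constants $c,C$ depend only on $n$ and $M$, and in particular not on $s$. Condition (\ref{win1}) determines the leading part of the energy and the behavior away from $P$.

\begin{lemma}\label{farfield}
Every $(M,s)$-window has a subsequence with the following properties.
\begin{enumerate}
\item There is a constant $\Theta\in[c,C]$ such that, in $\Cyl_7$ and for $a,b\in\{1,2\}$,
\[
\lambda_j^{-1}e_j\,dz\wto\Theta\,\Ha^k\llcorner P,\qquad\lambda_j^{-1}\la\partial_{x_a}u_j,\partial_{x_b}u_j\ra\,dz\wto\delta_{ab}\,\Theta\,\Ha^k\llcorner P.
\]
\item On compact subsets of $\Cyl_7\setminus P$, we have $|u_j|\to1$ uniformly, $W_j\to0$ in $L^1$, and $u_j\to e^{i(d\vartheta+\phi)}$ in $H^1$. Here $d\in\mathbb{Z}$, the function $\phi$ is harmonic in all of $\Cyl_7$, and
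\[
|d|+\sup_{\Cyl_5}|\nabla\phi|\leq C.
\]
\end{enumerate}
\end{lemma}

Condition (\ref{win2}) locates the vortex more precisely. For a straight vortex displaced from $P$ by a small distance $b$, the integral of $|x\cdot\nabla_xu|^2$ is roughly $\lambda b^2$. Heights should therefore be measured in units of $\lambda^{-1/2}$.

\begin{proposition}\label{height}
Along a further subsequence, there is $h\in W^{1,2}(B'_2;\R^2)$ with $\|h\|_{W^{1,2}}\leq C$ such that
\[
\limsup_{j\to\infty}\int_{\Cyl_t(y_0)}\big|\big(x-\lambda_j^{-1/2}\ell(y)\big)\cdot\nabla_xu_j\big|^2\leq C\bigg(\int_{B'_{2t}(y_0)}|h-\ell|^2+s^2+t^{k+4}\bigg)
\]
for every affine $\ell:\R^k\to\R^2$ and every ball $B'_{2t}(y_0)\subset B'_2$ with $t\geq s$.
\end{proposition}

\begin{proof}[Proof of Lemma \ref{farfield}]
Use (\ref{pohozaev}) with $\chi=(60-\varrho^2)_+b(y)$, where $b\geq0$ is supported in $B'_8$ and equals $1$ on $B'_7$. With (\ref{win1}), this gives
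\begin{equation}\label{secondmoment}
\int_{\Cyl_7}|x|^2e_j\leq C.
\end{equation}

Let $\nu$ and $\Gamma_{ab}$ be subsequential limits of the two sequences of measures in (1). By (\ref{secondmoment}), they are supported on $P$. Since $\nabla_yu_j$ is bounded in $L^2$, the limit of $\lambda_j^{-1}\mathbf{T}_j$ is block diagonal, with blocks $\nu I_2-\Gamma$ and $\nu I_k$. It is divergence free. Testing with the fields $x_a\psi\,\partial_{x_b}$, for $\psi\in C_c^\infty(\Cyl_7)$, gives $\Gamma=\nu I_2$. Testing with $\psi\,\partial_{y_i}$ gives $\nu=\Theta\Ha^k\llcorner P$ with $\Theta$ constant. The upper bound on $\Theta$ follows from (\ref{win1}). The lower bound follows from Theorem \ref{clearing}, applied on the unit ball about a point of $S_j\cap\Cyl_5$.

Away from $P$ the energy is locally bounded, so Theorem \ref{clearing} shows that $|u_j|\to1$ locally uniformly there. On a ball compactly contained in $\Cyl_7\setminus P$, write $u_j=\rho_je^{i\psi_j}$ with $\psi_j\wto\psi$ in $H^1$. The equation becomes
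\[
\operatorname{div}(\rho_j^2\nabla\psi_j)=0,\qquad-\Delta\rho_j+\rho_j|\nabla\psi_j|^2=\eps_j^{-2}\rho_j(1-\rho_j^2).
\]
Let $\chi$ be a cutoff function in the ball. Testing the first equation with $\chi^2(\psi_j-\psi)$ shows that the convergence is locally strong, and the limit $\psi$ is harmonic. Testing the second with $\chi^2(1-\rho_j)$ gives
\[
\int\chi^2\big(|\nabla\rho_j|^2+W_j\big)\leq C(\chi)\sup_{\operatorname{spt}\chi}(1-\rho_j)\to0.
\]
This proves the convergence in (2), with $\phi$ harmonic in $\Cyl_7\setminus P$. By (\ref{secondmoment}), $|d|\leq C$ and $\int_{\Cyl_7}|x|^2|\nabla\phi|^2\leq C$. Now combine the Poincar\'e inequality on $\Cyl_7\cap\{|x|>1\}$ with Hardy's inequality
\[
\int_0^7v^2\varrho\,d\varrho\leq\int_0^7(v')^2\varrho^3\,d\varrho\qquad\text{when }v(7)=0.
\]
We get $\|\phi-\phi_0\|_{L^2(\Cyl_7)}\leq C$ for some constant $\phi_0$.

It remains to show that $\phi$ is harmonic across $P$, since the gradient bound then follows from interior estimates. Split $\xi\in C_c^\infty(\Cyl_7)$ as $\xi_0+\xi_1$, where $\xi_0=a(\varrho)\xi(0,y)$ and $a$ is a cutoff equal to $1$ near $0$. Then $|\xi_1|\leq C(\xi)|x|$. Cutting $\xi_1$ off at distance $t$ from $P$ changes $\int\phi\,\Delta\xi_1$ by at most
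\[
C(\xi)\,t^{-1}\int_{\{|x|<2t\}}|\phi|\leq C(\xi)\|\phi\|_{L^2(\{|x|<2t\})}\to0.
\]
Hence $\int\phi\,\Delta\xi_1=0$.

For $\xi_0$, we pass to the limit in $\int\la iu_j,\nabla u_j\ra\cdot\nabla\xi_0=0$. This is allowed because $\nabla_x\xi_0$ vanishes near $P$ and $\nabla_yu_j$ is bounded in $L^2$. Since $\nabla\vartheta\cdot\nabla\xi_0=0$, we obtain $\int\nabla\phi\cdot\nabla\xi_0=0$. Integrating by parts on $\{|x|>t\}$ produces no boundary term for small $t$, and so $\int\phi\,\Delta\xi_0=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{height}]
Tile $\R^k$ by cubes $q$ of side $a=s/(10\sqrt k)$, and keep those which meet $B'_{5/2}$. Put $\hat q=D_a\times q$. Write $q\sim q'$ if the two cubes are equal or share a face. By Lemma \ref{farfield}(1), for large $j$ and all $v\in\R^2$,
\begin{equation}\label{isotropy}
\mu_j(\hat q)\geq ca^k,\qquad\int_{\hat q}|v\cdot\nabla_xu_j|^2\geq c\lambda_ja^k|v|^2.
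\end{equation}
In each $\hat q$, choose a point $z_q=(x_q,y_q)$, depending on $j$, at which $G_j(\cdot,s)$ does not exceed its $\mu_j$-average over $\hat q$. By (\ref{win2}),
\[
\sum_qa^kG_j(z_q,s)\leq C.
\]
If $q\sim q'$, then $\hat q'\subset B_s(z_q)$. Separating the $x$ and $y$ parts of $(z-z_q)\cdot\nabla u_j$, we find
\begin{equation}\label{cellpinch}
\sum_{q\sim q'}\int_{\hat q'}|(x-x_q)\cdot\nabla_xu_j|^2\leq C\sum_qs^{k+2}G_j(z_q,s)+Cs^2\int_{\Cyl_3}|\nabla_yu_j|^2\leq Cs^2.
\end{equation}

Put $h_q=\lambda_j^{1/2}x_q$. Write $x_q-x_{q'}=(x-x_{q'})-(x-x_q)$ and $x_q=x-(x-x_q)$. Then (\ref{isotropy}), (\ref{cellpinch}) and (\ref{win1}) give
\[
\sum_{q\sim q'}a^k|h_q-h_{q'}|^2\leq Cs^2,\qquad\sum_qa^k|h_q|^2\leq C.
\]
There are finitely many cubes, so we may assume that each $h_q$ converges as $j\to\infty$. Let $h^0$ be the step function with these limiting values. Let $h(y)$ be the average of $h^0$ over the cube of side $a$ centered at $y$. The last two bounds imply
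\[
\|h\|_{W^{1,2}(B'_2)}\leq C,\qquad\|h-h^0\|_{L^2(B'_2)}\leq Cs.
\]

On $\hat q$, the integrand in the proposition is at most
\[
2|(x-x_q)\cdot\nabla_xu_j|^2+2\lambda_j^{-1}|h_q-\ell(y)|^2|\nabla_xu_j|^2.
\]
The cubes meeting $B'_t(y_0)$ lie in $B'_{2t}(y_0)$. By (\ref{cellpinch}) and Lemma \ref{farfield}(1), the region $\{|x|<a\}$ contributes in the limit at most $Cs^2+C\int_{B'_{2t}(y_0)}|h^0-\ell|^2$. By Lemma \ref{farfield}(2), the contribution of $\{a\leq|x|<t\}$ converges to the integral of $|x\cdot\nabla_x\phi|^2$ over that part of $\Cyl_t(y_0)$. This is at most $Ct^{k+4}$.
\end{proof}

\section{Comparison with a Single Slice}\label{Comparison}

We now use minimality. The next proposition says that a minimizer which is almost invariant under dilations in $x$ is also almost independent of $y$. Note that none of its integrals is divided by $\lambda$. Let $\mathcal{A}=(D_1\setminus\overline{D}_{1/4})\times B'_1$.

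\begin{proposition}\label{slice}
Let $v_j$ be local minimizers in a neighborhood of $\overline{\Cyl}_1$, with $\eps_j\to0$. Suppose that
\[
\sup_j\int_{\Cyl_1}|\nabla_yv_j|^2<\infty,\qquad\int_{\Cyl_1}|x\cdot\nabla_xv_j|^2\to0.
\]
Suppose also that on $\mathcal{A}$ we have $|v_j|\to1$ uniformly, $W_j\to0$ in $L^1$, and $v_j\to e^{id\vartheta}$ in $H^1$. Then
\[
\int_{\Cyl_{1/2}}|\nabla_yv_j|^2\to0\qquad\text{and}\qquad\limsup_{j\to\infty}\sigma_j(B_{1/4})\leq\pi d^2\,\omega_k4^{-k}.
\]
\end{proposition}

By Proposition \ref{height}, these hypotheses can be met near almost every point of $P$ once $s\to0$. This gives a bound for the core measure in terms of the degree.

\begin{proposition}\label{density}
For each $m$, let $(u_{m,j})_j$ be an $(M,s_m)$-window of local minimizers, where $s_m\to0$. Suppose that each window satisfies the conclusions of Lemma \ref{farfield} and Proposition \ref{height}, with a degree $d$ independent of $m$. Suppose also that, in $\Cyl_7$, $\sigma_{m,j}\wto\sigma_m$ as $j\to\infty$ and $\sigma_m\wto\sigma_\infty$ as $m\to\infty$. Then $\sigma_\infty$ is supported on $P$, and
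\[
\sigma_\infty\llcorner\Cyl_2\leq\pi d^2\,\Ha^k\llcorner P.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{slice}]
We first adjust the lateral boundary values. For large $j$, we can write $v_j=\rho_je^{i(d\vartheta+\psi_j)}$ on $\mathcal{A}$, with $\rho_j\to1$ and $\psi_j\to0$ in $H^1$. Fix $\chi\in C_c^\infty(\mathcal{A};[0,1])$ equal to $1$ on $\partial D_{1/2}\times B'_{3/4}$. Put
\[
\tilde v_j=\big(\rho_j+\chi(1-\rho_j)\big)e^{i(d\vartheta+(1-\chi)\psi_j)}\quad\text{on }\mathcal{A},
\]
and $\tilde v_j=v_j$ elsewhere. Then $\tilde v_j-v_j\to0$ in $H^1$, both maps are bounded in $H^1(\mathcal{A})$, and $W(\tilde v_j)\leq W(v_j)$. Hence
\begin{equation}\label{almostmin}
E(\tilde v_j;\Cyl_1)\leq E(v_j;\Cyl_1)+o(1).
\end{equation}
Also $\tilde v_j=e^{id\vartheta}$ on $\partial D_{1/2}\times B'_{3/4}$. For $y\in B'_{3/4}$, define the following integrals over $D_{1/2}\times\{y\}$:
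\[
F(y)=\int\tfrac12|\nabla_x\tilde v_j|^2+W(\tilde v_j),\qquad Y(y)=\int|\nabla_y\tilde v_j|^2,\qquad X(y)=\int|x\cdot\nabla_x\tilde v_j|^2.
\]
Thus $\int Y$ is bounded and $\int X\to0$.

Fix $0<\delta<\frac14$, and let $y_j$ minimize $F+X/(2\delta^2)$ over $\overline{B'_{1/2}}$. Put
\[
t(y)=\min\Big\{1,\ \frac{\big||y|-\frac12\big|}{\delta}\Big\},\qquad y^*=\begin{cases}y&\text{if }|y|>\frac12,\\y_j&\text{if }|y|\leq\frac12.\end{cases}
\]
On $D_{1/2}\times B'_{3/4}$, define
\[
w(x,y)=\begin{cases}\tilde v_j\big(x/t(y),y^*\big)&\text{if }|x|<t(y)/2,\\ e^{id\vartheta}&\text{if }|x|\geq t(y)/2.\end{cases}
\]
This map has the boundary values of $\tilde v_j$, and we extend it by $\tilde v_j$.

We estimate its energy slice by slice. Shrinking a disc preserves the Dirichlet integral and decreases the potential term. The added annulus has energy $\pi d^2\log(1/t)$. Therefore
\[
\int_{D_{1/2}\times\{y\}}\tfrac12|\nabla_xw|^2+W(w)\leq F(y^*)+\pi d^2\log\frac1{t(y)},
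\]
and $\int\log(1/t)\,dy\leq C\delta$. For $|y|>\frac12$, the substitution $x=tx'$ gives
\[
\int_{D_{1/2}\times\{y\}}|\nabla_yw|^2=\int_{D_{1/2}\times\{y\}}\big|t\,\nabla_y\tilde v_j-(x\cdot\nabla_x\tilde v_j)\nabla t\big|^2\leq\Big(\sqrt{Y(y)}+\frac{\sqrt{X(y)}}{\delta}\Big)^2.
\]
For $|y|<\frac12$ the term $\nabla_y\tilde v_j$ is absent, and the bound is $X(y_j)/\delta^2$.

In particular $\nabla w\in L^2$. The map $w$ is bounded, and it is locally Lipschitz outside the set $\{x=0,\ |y|=\frac12\}$, which has codimension three. So $w\in H^1$, and $w-v_j$ has compact support in $\Cyl_1$. By minimality and (\ref{almostmin}), $E(\tilde v_j;\Cyl_1)\leq E(w;\Cyl_1)+o(1)$. Cancelling the common terms, we obtain
\[
\int_{B'_{1/2}}\Big(F+\frac Y2\Big)\leq|B'_{1/2}|\Big(F(y_j)+\frac{X(y_j)}{2\delta^2}\Big)+\int_{B'_{3/4}}\Big(\frac{\sqrt{XY}}{\delta}+\frac{X}{2\delta^2}\Big)+Cd^2\delta+o(1).
\]
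By the choice of $y_j$, the first term on the right is at most $\int_{B'_{1/2}}(F+X/(2\delta^2))$. The integrals of $F$ cancel, and all terms containing $X$ tend to zero. Hence $\limsup_j\int_{B'_{1/2}}Y\leq Cd^2\delta$. Letting $\delta\to0$ proves the first conclusion.

For the second, use (\ref{pohozaev}) with $\chi=a(\varrho)b(y)$. Here $a\geq0$ equals $1$ on $[0,\frac14]$ and vanishes on $[\frac12,\infty)$, and $0\leq b\in C_c^\infty(B'_{1/2})$. By our hypotheses, the right side of (\ref{pohozaev}) converges to
\[
\int b\,dy\int_0^\infty-\varrho\,a'(\varrho)\,\frac{d^2}{2\varrho^2}\,2\pi\varrho\,d\varrho=\pi d^2\int b\,dy.
\]
Letting $b$ decrease to the indicator function of $\overline{B'_{1/4}}$, we find
\[
\limsup_j\int_{\Cyl_{1/4}}2W_j\leq\pi d^2\omega_k4^{-k}.
\]
Now apply (\ref{sigmatilt}) with $\Pi=P$, together with the first conclusion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{density}]
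By (\ref{sigmaW}) and Lemma \ref{farfield}(2), each $\sigma_m$ is supported on $P$. So is $\sigma_\infty$. We identify $P$ with $\R^k$.

We first show that $\sigma_\infty$ is absolutely continuous. By (\ref{sigmaW}), $\sigma_{m,j}(B_{s_m/2}(z))\leq Cs_m^kG_{m,j}(z,s_m)$. Integrating with (\ref{win2}) and letting $j\to\infty$ gives
\[
(\sigma_m\otimes\sigma_m)\big\{(y,y')\in B'_3\times B'_3:|y-y'|<s_m/2\big\}\leq Cs_m^k.
\]
It follows that the functions $y\mapsto\sigma_m(B'_{s_m/4}(y))/|B'_{s_m/4}|$ are bounded in $L^2(B'_2)$. They converge weakly to $\sigma_\infty$, which therefore has an $L^2$ density on $B'_2$. We must bound this density almost everywhere.

Let $h_m$ and $\phi_m$ be the functions given by Proposition \ref{height} and Lemma \ref{farfield}. After passing to subsequences, $h_m\to h$ in $L^2(B'_2)$ with $h\in W^{1,2}$. We may also assume that $|\nabla_yu_{m,j}|^2dz\wto\nu_m$ and $\nu_m\wto\nu$, for finite measures $\nu_m,\nu$ on $\Cyl_7$. Almost every $y_0\in B'_2$ has the following properties:
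\begin{itemize}
\item it is a Lebesgue point of the density of $\sigma_\infty$;
\item $\nu(\overline{\Cyl_t(y_0)})=O(t^k)$ as $t\to0$;
\item $\int_{B'_t(y_0)}|h-\ell|^2=o(t^{k+2})$ for some affine map $\ell$.
\end{itemize}
The second property is differentiation of the projection of $\nu$ to $\R^k$. The third is the $L^2$ differentiability of Sobolev functions \cite[Chapter 6]{EG}. Fix such $y_0$ and $\ell$.

Let $P_{m,j}$ be the graph of $\lambda_{m,j}^{-1/2}\ell$, and let $z_{m,j}$ be its point over $y_0$. Choose rotations $O_{m,j}$, tending to the identity as $j\to\infty$, which make $P$ parallel to $P_{m,j}$. For small $t$, put
\[
v(z)=v_{t,m,j}(z)=e^{-i\phi_m(0,y_0)}\,u_{m,j}(z_{m,j}+tO_{m,j}z).
\]
For large $j$, this change of variables takes $\Cyl_1$ into $\Cyl_{2t}(y_0)$. We check the hypotheses of Proposition \ref{slice}, letting first $j\to\infty$, then $m\to\infty$, and finally $t\to0$.

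We have
\[
|\nabla_{P_{m,j}}u_{m,j}|^2\leq C|\nabla_yu_{m,j}|^2+C|\nabla\ell|^2\lambda_{m,j}^{-1}|\nabla_xu_{m,j}|^2.
\]
By Lemma \ref{farfield}(1), it follows that
\begin{equation}\label{tiltedtilt}
\limsup_m\limsup_j\int_{\Cyl_1}|\nabla_yv|^2\leq Ct^{-k}\nu(\overline{\Cyl_{2t}(y_0)})+C|\nabla\ell|^2,
\end{equation}
which stays bounded as $t\to0$.

Next, the normal vector from $P_{m,j}$ to a point $(x,y)$ differs from $(x-\lambda_{m,j}^{-1/2}\ell(y),0)$ by a vector tangent to $P_{m,j}$, of length $O(\lambda_{m,j}^{-1/2})$. The tangential derivatives are bounded in $L^2$, so this difference contributes nothing as $j\to\infty$. Proposition \ref{height} therefore gives
\begin{equation}\label{tiltedradial}
\limsup_m\limsup_j\int_{\Cyl_1}|x\cdot\nabla_xv|^2\leq Ct^{-k-2}\int_{B'_{4t}(y_0)}|h-\ell|^2+Ct^2,
\end{equation}
which tends to zero with $t$.

Finally, as $j\to\infty$, Lemma \ref{farfield}(2) shows that on $\mathcal{A}$ we have $|v|\to1$ uniformly and $W(v)\to0$ in $L^1$. It also shows that $v$ converges in $H^1(\mathcal{A})$ to
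\[
\exp i\big(d\vartheta+\phi_m((0,y_0)+tz)-\phi_m(0,y_0)\big).
\]
This map is within $Ct$ of $e^{id\vartheta}$ in $H^1(\mathcal{A})$, uniformly in $m$.

Let $t_i\to0$. Using (\ref{tiltedtilt}) and (\ref{tiltedradial}), choose $m_i$ and then $j_i$ so large that the maps $v_{t_i,m_i,j_i}$ satisfy the hypotheses of Proposition \ref{slice}. By lower semicontinuity on open balls, we can also arrange that their core measures give $B_{1/4}$ a mass of at least $t_i^{-k}\sigma_\infty(B'_{t_i/4}(y_0))-1/i$. Proposition \ref{slice} now shows that the density of $\sigma_\infty$ at $y_0$ is at most $\pi d^2$.
\end{proof}

\section{The Core Estimate}\label{Core}

A vortex of degree $d$ carries energy at least $\pi d^2\log2$ per unit area in each dyadic shell around it. By Proposition \ref{density}, the energy of a typical shell therefore controls the core measure. To obtain the sharp constant in Theorem \ref{corebound}, we average first over scales and then over centers.

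\begin{proof}[Proof of Theorem \ref{corebound}]
Suppose that the theorem fails. By (\ref{sigmaW}) and Lemma \ref{potential}, the measures $\sigma_j$ are locally bounded. We can therefore find an open set $U$ with $K\subset U\Subset\Omega$, a number $\gamma\in(0,\frac14)$, and a subsequence, such that
\[
\sigma_j(K)\to a>0,\qquad\lambda_j^{-1}E(u_j;U)\to b<(1-2\gamma)^2a.
\]
Fix $s\in(0,\frac1{10})$. The constants below may depend on the sequence and on $U,\gamma,R,L$, but not on $s$ or $j$.

\emph{Choice of a scale.} For $r>0$, define measures on $U$ by
\begin{align*}
\beta_{j,r}&=\frac{e_j}{\log2}\,{\bf1}_{\{sr<\dist(z,S_j)<2sr\}}\,dz,\\
\kappa_{j,r}&=\big(1+G_j(z,20r)+G_j(z,sr)\big)(\mu_j+\sigma_j).
\end{align*}
Average over $r\in[\eps_j^{1-\gamma},\eps_j^\gamma]$ with respect to $dr/r$. This interval has measure $(1-2\gamma)\lambda_j$. Since
\[
\int_0^\infty\beta_{j,r}(U)\,\frac{dr}r\leq E(u_j;U),
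\]
the average of $\beta_{j,r}(U)$ is less than $(1-2\gamma)a$ for large $j$. By (\ref{pinchsum}) and monotonicity, the average of $\kappa_{j,r}(U)$ is at most a constant $C_1$. Put $c_1=\gamma a/(2C_1)$. For large $j$, there is then a radius $r=r_j$ in the interval such that
\[
\beta_{j,r}(U)+c_1\kappa_{j,r}(U)<(1-\gamma)\sigma_j(K).
\]

\emph{Choice of a center.} Every finite measure $\nu$ satisfies $\int\nu(B_t(p))\,dp=|B_t|\,\nu(\R^n)$. Hence there is a point $p=p_j$ with
\begin{equation}\label{selected}
\beta_{j,r}(B_r(p))+20^{-n}c_1\kappa_{j,r}(B_{20r}(p))<(1-\gamma)\sigma_j(K\cap B_r(p)).
\end{equation}
The right side is positive. For large $j$, it follows that $B_{50r}(p)\subset U$ and that $S_j$ meets $B_{2r}(p)$. Since $\log(r/\eps_j)\geq\gamma\lambda_j$, Theorem \ref{clearing} gives $\mu_j(B_{3r}(p))\geq cr^k$. As $\kappa_{j,r}\geq\mu_j$ on $U$, inequality (\ref{selected}) implies $\sigma_j(B_r(p))\geq cr^k$.

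For an upper bound, (\ref{sigmaW}) gives $\sigma_j(B_r(p))\leq Cr^kG_j(z,20r)$ for every $z\in B_r(p)$. Integrating in $z$ against $\sigma_j$ and using (\ref{selected}), we get
\[
\sigma_j(B_r(p))^2\leq Cr^k\kappa_{j,r}(B_r(p))\leq Cr^k\sigma_j(B_r(p)).
\]
Altogether,
\begin{equation}\label{twosided}
cr^k\leq\sigma_j(B_r(p))\leq Cr^k,\qquad\kappa_{j,r}(B_{20r}(p))\leq Cr^k.
\end{equation}

\emph{Choice of a plane.} Rescale so that $r=1$, keeping the same notation. The new parameter $\eps_j/r_j$ tends to zero, and the new $\lambda_j$ is comparable to the old one. Thus $\mu_j(B_3(p))\geq c$. By monotonicity, $\mu_j(B_t(z))\leq Ct^k$ for all $z\in B_{20}(p)$ and $t\leq20$.

By (\ref{twosided}) and Chebyshev's inequality, for a large constant $C_2$ the set
\[
F=\{z\in B_3(p):G_j(z,20)\leq C_2\}
\]
has $\mu_j(F)\geq c/2$. On the other hand, the $t$-neighborhood of any affine $(k-1)$-plane has $\mu_j$-measure at most $Ct$ in $B_3(p)$. So, for a fixed small $t$, we can choose $z_0,\dots,z_k\in F$ such that each point is at distance at least $t$ from the affine span of its predecessors. For each $i$,
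\[
\int_{B_{17}(p)}|(z-z_i)\cdot\nabla u_j|^2+W_j\leq C.
\]
Choose coordinates in which the affine span of the $z_i$ is $P$ and $p=(x_p,0)$. Then $|x_p|\leq3$ and $\Cyl_8\subset B_{17}(p)$. Subtracting the radial derivatives bounds $(z_i-z_0)\cdot\nabla u_j$ in $L^2(\Cyl_8)$, and hence bounds $\nabla_yu_j$. The estimate for $z_0$ then bounds $x\cdot\nabla_xu_j$. This is (\ref{win1}), while (\ref{win2}) follows from (\ref{twosided}). Also, $S_j$ meets $B_2(p)\subset\Cyl_5$.

We have produced an $(M,s)$-window of local minimizers, with $M$ independent of $s$. By (\ref{selected}) and (\ref{twosided}), it satisfies
\begin{equation}\label{deficit}
\sigma_j(B_1(p))\geq c,\qquad\frac1{\log2}\int_{B_1(p)\cap\{s<\dist(z,S_j)<2s\}}e_j\leq(1-\gamma)\,\sigma_j(B_1(p)).
\end{equation}

\emph{The contradiction.} Carry out this construction for a sequence $s_m\to0$. The degrees of the windows are bounded, so after passing to subsequences we are in the situation of Proposition \ref{density}. We may assume that the centers satisfy $p_{m,j}\to p_m$ and $p_m\to p_\infty$. Put $A=\Ha^k(P\cap B_1(p_\infty))$. The sphere $\partial B_1(p_\infty)$ meets $P$ in an $\Ha^k$-null set, and so
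\begin{equation}\label{upperfinal}
c\leq\limsup_m\limsup_j\sigma_{m,j}(B_1(p_{m,j}))\leq\sigma_\infty(\overline{B_1(p_\infty)})\leq\pi d^2A.
\end{equation}
In particular, $d\neq0$ and $A>0$.

Fix $m$. Since $d\neq0$, for large $j$ each disc $D_1\times\{y\}$ with $|y|<5$ contains a zero of $u_{m,j}$. By Lemma \ref{farfield}(2), the sets $S_{m,j}\cap\Cyl_6$ lie in shrinking neighborhoods of $P$. Thus $\dist(z,S_{m,j})\to|x|$ uniformly on $\Cyl_2$.

A circle-valued map of degree $d$ on $D_{2s_m}\setminus D_{s_m}$ has energy at least $\pi d^2\log2$. By Lemma \ref{farfield}(2), the lower limit in $j$ of the shell term in (\ref{deficit}) is therefore at least
\[
\pi d^2\,\big|\{y:D_{2s_m}\times\{y\}\subset B_1(p_m)\}\big|.
\]
This tends to $\pi d^2A$ as $m\to\infty$. Now (\ref{deficit}) and (\ref{upperfinal}) give $\pi d^2A\leq(1-\gamma)\pi d^2A$, which is impossible.
\end{proof}

\section{Convergence of Area}\label{Area}

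It remains to pass from the core measure to the zero set. We first show that almost all of the core is made of straight vortices.

\begin{lemma}\label{regular}
Under Assumption \ref{standing}, let $K\subset\Omega$ be compact, let $\delta>0$, and let $N_j$ be the set of points of $K$ which are not $\delta$-regular for $u_j$. Then
\[
\eps_j^{-2}|S_j\cap N_j|+\Ha^k(Z(u_j)\cap N_j)\to0.
\]
\end{lemma}

\begin{proof}
Let $K'\subset\Omega$ be a compact neighborhood of $K$. Since $L$ is arbitrary in Theorem \ref{corebound},
\begin{equation}\label{tiltzero}
\eps_j^{-2}\int_{S_j\cap K'}\tau_j\to0.
\end{equation}
We claim that there is $\tau_0>0$ such that $\tau_j\geq\tau_0$ on $S_j\cap B_{\eps_j}(N_j)$ for large $j$.

Otherwise, along a subsequence, there are points $z_j$ in these sets with $\tau_j(z_j)\to0$. We may assume that $u_j(z_j+\eps_j\,\cdot)$ converges in $C^\infty_{\rm loc}$ to an entire local minimizer $U$ with $|U(0)|\leq\frac12$. There is a $k$-plane $\Pi$ with $\nabla_\Pi U=0$ in $B_1$, and hence everywhere by analyticity.

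The restriction of $U$ to $\Pi^\perp$ is a local minimizer in two dimensions. Indeed, a compactly supported improvement could be applied over a ball of radius $r$ in $\Pi$ and cut off in a layer of unit width. This would save $cr^k$ at a cost of $Cr^{k-1}$. The restriction is not constant, because $|U(0)|\leq\frac12$ and the zero solution is unstable. By Theorem \ref{planar}, $U$ is a straight vortex. Then every point of $B_{\eps_j}(z_j)$ is $\delta$-regular for large $j$, contrary to $z_j\in B_{\eps_j}(N_j)$.

The claim and (\ref{tiltzero}) give $\eps_j^{-2}|S_j\cap B_{\eps_j}(N_j)|\to0$. The lemma now follows from (\ref{areavolume}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLocal}]
Put $\zeta_j=\Ha^k\llcorner Z(u_j)$. Theorem \ref{ThmStable} gives the local bound in (1), and Lemma \ref{regular} gives (3). Pass to a subsequence with $\zeta_j\wto\zeta$.

We begin by concentrating the Jacobian on the core. Choose a smooth function $P_0\geq0$ on $[0,1]$, supported in $[0,\frac14)$, with $\pi\int_0^1P_0=1$. Put
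\[
\tilde J_j=P_0(|u_j|^2)\,Ju_j,\qquad\alpha_j=|\tilde J_j|\,dz\leq C\eps_j^{-2}{\bf1}_{S_j}\,dz.
\]
The function $P_1(t)=\frac1{2t}\int_0^t(P_0-\pi^{-1})$ is smooth and vanishes at $t=1$. A direct computation gives
\[
\tilde J_j-\pi^{-1}Ju_j=d\big(P_1(|u_j|^2)(u_j^1\,du_j^2-u_j^2\,du_j^1)\big).
\]
The $1$-form on the right is bounded by $C(1-|u_j|^2)|\nabla u_j|\leq C\eps_je_j$, so it tends to zero in $L^1_{\rm loc}$. Hence $\tilde J_j\to T$. By Lemma \ref{potential}, the measures $\alpha_j$ are locally bounded. By Lemma \ref{regular}, the points which are not $\delta$-regular have locally vanishing mass for both $\alpha_j$ and $\zeta_j$.

Fix $\eta\in(0,1)$. Choose $R$ large and then $\delta$ small, and put $b_j=\omega_k(R\eps_j)^k$. At each $\delta$-regular point $z\in S_j$, the axis of the approximating vortex passes within $C\eps_j$ of $z$. Recall that $V$ is a diffeomorphism onto the unit disc. Together with (\ref{BMR}) and the implicit function theorem, this gives the following properties.
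\begin{itemize}
\item[(a)] The set $Z(u_j)\cap B_{2R\eps_j}(z)$ lies in a $C^1$-small graph over the axis. In particular, $\zeta_j(B_{R\eps_j}(z'))\leq(1+\eta)b_j$ for all $z'\in B_{R\eps_j}(z)$.
\item[(b)] Each of the measures $\zeta_j$, $\alpha_j$ and $\frac2\pi W_j\,dz$ gives $B_{R\eps_j}(z)$ a mass between $(1-\eta)b_j$ and $(1+\eta)b_j$.
\item[(c)] On $S_j\cap B_{R\eps_j}(z)$, the differential $du_j$ has rank two, and its kernel is within $\eta$ of the direction of the axis.
\end{itemize}

\emph{The upper bound.} Let $K\subset\Omega$ be compact, let $K'\subset\Omega$ be a compact neighborhood of $K$, and let $Z'_j$ be the set of $\delta$-regular zeros in $K$. By (b), Fubini's theorem and (a),
\[
\pi(1-\eta)b_j\,\zeta_j(Z'_j)\leq\int_{Z'_j}\bigg(\int_{B_{R\eps_j}(z)}2W_j\bigg)d\zeta_j(z)\leq(1+\eta)b_j\,\sigma_j(K').
\]
Apply Theorem \ref{corebound} and Lemma \ref{regular}. Then let $\eta\to0$ and let $K'$ decrease to $K$. We obtain $\limsup_j\zeta_j(K)\leq\mu(K)$ for every compact $K$. Applying this to compact neighborhoods of a given compact set shows that $\zeta\leq\mu$.

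\emph{The lower bound and the tangent planes.} Let $\Psi$ be a continuous function of compact support on $\Omega\times\mathrm{Gr}(k,n)$. Put $\Psi_j(z)=\Psi(z,\ker du_j(z))$ where $du_j$ has rank two, and $\Psi_j=0$ elsewhere. Consider
\[
I_j=\frac1{b_j}\iint_{|z-z'|<R\eps_j}\Psi_j(z)\,d\alpha_j(z)\,d\zeta_j(z').
\]
Both measures give each ball of radius $R\eps_j$ a mass of at most $C(R)b_j$; for $\zeta_j$ this is Theorem \ref{unitbound}. Pairs in which either point is not $\delta$-regular therefore contribute $o(1)$. Integrating first in $z'$ and using (b), we get
\[
\Big|I_j-\int\Psi_j\,d\alpha_j\Big|\leq C\eta+o(1),
\]
with $C$ independent of $R$ and $\delta$. By (c), replacing $\Psi_j(z)$ with $\Psi_j(z')$ changes $I_j$ by at most $C\omega_\Psi(3\eta)+o(1)$, where $\omega_\Psi$ is the modulus of continuity of $\Psi$. We can then integrate first in $z$ and use (b) again. Since $\eta$ is arbitrary,
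\begin{equation}\label{transfer}
\int\Psi_j\,d\alpha_j-\int\Psi_j\,d\zeta_j\to0.
\end{equation}

Taking $\Psi$ independent of the plane shows that $\alpha_j\wto\zeta$. Since $\tilde J_j\to T$, lower semicontinuity of mass gives $\|T\|\leq\zeta$. This completes the proof of (1).

Finally, suppose that $\zeta=\|T\|$. Then $\tilde J_j\wto T$ as vector measures, and $|\tilde J_j|\,dz\wto\|T\|$. Where it is nonzero, $\tilde J_j$ corresponds to a simple $k$-vector spanning $\ker du_j$. Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP} therefore gives
\[
\int\Psi_j\,d\alpha_j\to\int\Psi(z,\operatorname{Tan}(T,z))\,d\|T\|(z).
\]
At each $\delta$-regular zero, $\ker du_j$ is the tangent plane of $Z(u_j)$. Hence (\ref{transfer}) and Lemma \ref{regular} give the varifold convergence in (2).
\end{proof}

\end{document}
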